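\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Psef}{Psef}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\newtheorem{notation}{Notation}[section]
\newtheorem{dfn}{Definition}[section]

\begin{document}

\begin{center}
{\LARGE\bf Nef and effective cycles on Fano hypersurfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
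\end{center}

\begin{abstract}
For every degree $d\ge 3$ and every even $n\ge 1200$, we show that the Fermat variety of degree $d$ and dimension $n$ has two nef classes of codimension $\frac n2$ with negative intersection number. Hence Grothendieck's question on the positivity of nef cycles has a negative answer for Fano manifolds of Picard number one, and even for cubic hypersurfaces. The proof bounds the periods of all subvarieties of middle dimension in terms of their degree. We also determine the effective cone of a very general even dimensional hypersurface having a given cone as a hyperplane section. As an application, for every $d\ge4$ and every even $n\ge 4$ we obtain smooth hypersurfaces whose cone of pseudoeffective cycles is not polyhedral. Among them are quartic fourfolds with a circular cone of surfaces.
\end{abstract}

\section{Introduction}

Let $X\subseteq\P^{n+1}$ be a smooth complex hypersurface of degree $d$, with hyperplane class $h$. By the Lefschetz theorem its effective cycles of dimension $k\neq\frac n2$ span a half-line in cohomology. So $X$ has an interesting cone of cycles only when $n=2k$ is even, and then it has just one. We denote by $\Num(X)\subseteq H^n(X,\R)$ the space spanned by the $k$-dimensional subvarieties, by $\Eff(X)$ the convex cone they generate, and by $\Psef(X)$ its closure, the \textit{pseudoeffective cone}. A class in $\Num(X)$ is \textit{nef} if it meets every $k$-dimensional subvariety non-negatively.

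Two basic facts govern the corresponding cones of curves and divisors. Nef classes are pseudoeffective, and on a Fano manifold the pseudoeffective cones are rational polyhedral. We ask whether these facts survive for the middle cycles of a hypersurface with $n\ge4$ and $d\le n+1$, which is a Fano manifold of Picard number one. Neither of them does. We start with the first.

\begin{thm}
\label{nef}
Let $d\ge 3$, let $n\ge 1200$ be even, and let
$$
X=\{x_0^d+\cdots+x_{n+1}^d=0\}\subseteq\P^{n+1}
$$
be the Fermat variety. There are rational classes $\delta_1,\delta_2\in\Num(X)$, lying in the interior of the nef cone, such that
$$
\delta_1\cdot\delta_2<0.
$$
In particular $\delta_1$ and $\delta_2$ are nef and not pseudoeffective.
\end{thm}

To prove that a class is nef one has to control its periods over all subvarieties, and these are far from being classified. Theorem \ref{nef} is deduced from the following uniform estimate.

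\begin{thm}
\label{bound}
Let $X$ be the Fermat variety of degree $d\ge3$ and dimension $n=2k\ge4$. There is a primitive class $\gamma\in\Num(X)$, which is a real combination of linear cycles, such that $\gamma\cdot\gamma=(-1)^kd$ and
\begin{equation}
\label{mainbound}
\left|\int_Z\gamma\right|\le\varepsilon_n\deg(Z),\qquad \varepsilon_n:=6\,(n+2)^{\frac74}\left(\frac{39}{40}\right)^{k+1},
\end{equation}
for every subvariety $Z\subseteq X$ of dimension $k$.
\end{thm}

Thus $\gamma$ has the same length as $h^k$, but its periods over effective cycles are exponentially smaller. This cannot happen on a surface, where a nef divisor has non-negative square.

The proof of Theorem \ref{bound} uses explicit differential forms. Certain eigenclasses of $X$ are represented on the affine cone by products of $1$-forms in one variable, and we identify these classes by their periods over a linear cycle (see \S\ref{periods}, Proposition \ref{eI}). On the cone over any subvariety the density of such a product is a determinant. We bound the sum of the squares of these determinants in \S\ref{pfbound}, Lemma \ref{det}, and compare the result with an integral formula for the degree (see \S\ref{periods}, Proposition \ref{degree}). The comparison gains a fixed factor for each variable. A suitable choice of signs then gives one class $\gamma$ that works for all $Z$.

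In 1964, in a letter to Mumford, Grothendieck asked whether products of nef classes are nef, and in particular whether nef classes are pseudoeffective (see \cite[Remark 2.3]{DELV}). In 2010, Debarre, Ein, Lazarsfeld and Voisin found counterexamples on abelian varieties. They posed the problem of finding other varieties with this behaviour, and pointed out the lack of a geometric method to produce such classes \cite[Problem 6.12]{DELV}. In 2015, Ottem \cite{Ottem} showed that the variety of lines of a very general cubic fourfold is another example. These varieties have trivial canonical class. In the opposite direction, Li \cite{Li} proved that on smooth projective spherical varieties nef classes are effective and all the cones are rational polyhedral. This covers hypersurfaces of degree $d\le2$, so the range of degrees in Theorem \ref{nef} is optimal.

As for polyhedrality, Tschinkel observed that blowing up $\P^4$ along a suitable quartic surface gives a Fano fourfold whose cone of surfaces is not polyhedral \cite[Example 6.10]{DELV}. This example has Picard number two, and the phenomenon takes place inside the exceptional divisor. Muratore \cite{Muratore} proved polyhedrality for several classes of Fano manifolds with more positivity. Further non-polyhedral cones of higher dimensional cycles occur on blow-ups at points, see Coskun, Lesieutre and Ottem \cite{CLO} and the recent preprint \cite{Seshadri}. We know of no earlier Fano manifold of Picard number one with a non-polyhedral cone of cycles, or with a nef class that is not pseudoeffective. Our next result shows that the effective cone of a hypersurface occurs again in every higher even dimension, with the same degree.

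\begin{thm}
\label{cone}
Let $n=2k\ge4$, and let $Y=\{G(x)=0\}\subseteq\P^{n-1}$ be a smooth hypersurface of degree $d\ge3$. Let $g$ be a form of degree $d-1$ such that
$$
X=\{G(x)+u\cdot g(x,u,z)=0\}\subseteq\P^{n+1}
$$
is smooth. Let $\cn:\Num(Y)\to\Num(X)$ be the map sending a subvariety of $Y$ to the cone over it inside $X\cap\{u=0\}$.
\begin{itemize}
\item[(i)] There is a linear map $\Phi:\Num(X)\to\Num(Y)$ such that $\Phi\circ\cn=\mathrm{id}$ and $\Phi(\Eff(X))=\Eff(Y)$.
\item[(ii)] If $g$ is very general, then $\cn$ is an isomorphism, and
$$
\Eff(X)=\cn(\Eff(Y)),\qquad \Psef(X)=\cn(\Psef(Y)).
$$
\end{itemize}
\end{thm}

After enough iterations the hypersurface becomes Fano. Hence the Mori cone of any smooth surface of degree at least $3$ in $\P^3$ is the cone of middle cycles of a Fano manifold of Picard number one. Choosing the surface we get the last result.

\begin{thm}
\label{round}
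Let $n\ge4$ be even.
\begin{itemize}
\item[(i)] For every $d\ge4$ there is a smooth hypersurface $X$ of degree $d$ and dimension $n$ such that $\Psef(X)$ is not polyhedral. For $d=4$ one can take the Fermat variety.
\item[(ii)] For every $2\le\rho\le10$ there is a smooth quartic $X$ of dimension $n$ such that, in a basis of $\Num(X)$ formed by rational classes,
$$
\Psef(X)=\{(a,b)\in\R\times\R^{\rho-1}: a\ge\sqrt2\,\|b\|\}.
$$
This cone has irrational boundary rays for $\rho=2$, and is circular for $\rho\ge3$.
\end{itemize}
\end{thm}

\section{Cones of cycles and linear cycles}
\label{cones}

Let $X$ be a smooth hypersurface of dimension $n=2k$. By the Hodge--Riemann relations the intersection form is definite on the primitive part of $\Num(X)$. Hence it is non-degenerate on $\Num(X)$, which is therefore the space of real $k$-cycles modulo numerical equivalence. The nef cone $\Nef(X)$ is the dual of $\Psef(X)$.

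\begin{rmk}
\label{interior}
The class $h^k$ is interior to $\Nef(X)$. Indeed, each element $\beta$ of a basis of $\Num(X)$ is represented by a smooth form, so $|\int_Z\beta|$ is at most a constant times the volume of $Z$, which is proportional to $\deg(Z)$.
\end{rmk}

\begin{rmk}
\label{image}
Suppose that a linear map sends a convex cone $C$ onto a convex cone $C'$. If the closure $\overline C$ is polyhedral, so is $\overline{C'}$. In fact, the image of $\overline C$ is then polyhedral, hence closed, and it lies between $C'$ and $\overline{C'}$.
\end{rmk}

\begin{notation}
\label{not}
Until the end of \S\ref{pfnef}, $X=\{F=0\}$ is the Fermat variety, where $F=x_0^d+\cdots+x_{n+1}^d$, $d\ge3$ and $n=2k\ge4$. We put
$$
r:=k+1,\qquad N:=n+2=2r,\qquad \ii:=\sqrt{-1},\qquad \zeta:=e^{\pi\ii/d}.
$$
Let $\mathcal I$ be the set of subsets of $\{0,\ldots,n+1\}$ with $r$ elements. It is stable under taking complements $I\mapsto I^c$. The group $\mu_d^N$ acts diagonally on $X$. For $I\in\mathcal I$ we define
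$$
\chi_I(g):=\prod_{j\in I}g_j\prod_{j\notin I}g_j^{-1},\qquad V_I:=\{e\in H^n(X,\C): g^*e=\chi_I(g)e\ \text{ for all }g\in\mu_d^N\}.
$$
Finally $I_0:=\{0,2,\ldots,n\}$, and for $t\in\mu_d^r$ we have the linear cycles
$$
\Lambda_t:=\{x_{2j+1}=t_j\zeta x_{2j},\ j=0,\ldots,k\}\subseteq X,\qquad \Lambda:=\Lambda_{(1,\ldots,1)}.
$$
\end{notation}

Since $d\ge3$, the characters $\chi_I$ are distinct and non-trivial. So $V_I$ consists of primitive classes, and $V_I\cdot V_J=0$ unless $J=I^c$. We need two known facts. The first is that $\dim V_I=1$, see \cite[Theorem I]{Shioda}. The second is the intersection formula
\begin{equation}
\label{linear}
\Lambda_t\cdot\Lambda=\frac{1-(1-d)^{\#\{j\,:\,t_j=1\}}}{d},
\end{equation}
see Villaflor Loyola \cite[\S8]{Villaflor}. The exponent is $\dim(\Lambda_t\cap\Lambda)+1$. Together they let us read the length of an eigenclass from a single period.

\begin{prop}
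\label{length}
Every $e\in V_{I_0}$ is a complex combination of linear cycles, and
$$
e\cdot\bar e=(-1)^kd\left|\int_\Lambda e\right|^2.
$$
\end{prop}

\begin{proof}
We have $g^{-1}\Lambda=\Lambda_t$ with $t_j=g_{2j}/g_{2j+1}$, and $\chi_{I_0}(g)=t_0\cdots t_k$. So the component of $[\Lambda]$ in $V_{I_0}$ is $\lambda:=d^{-r}\sum_t(t_0\cdots t_k)^{-1}[\Lambda_t]$. By \eqref{linear},
$$
\lambda\cdot\Lambda=-\frac1d\left(\frac1d\Big(1-d+\sum_{t\in\mu_d\setminus\{1\}}t^{-1}\Big)\right)^r=\frac{(-1)^k}{d}.
$$
In particular $\lambda$ spans $V_{I_0}$. The component of $[\Lambda]$ in $V_{I_0^c}$ is $\bar\lambda$, so $\lambda\cdot\bar\lambda=\lambda\cdot\Lambda$. This proves the formula for $\lambda$, and hence for its multiples.
\end{proof}

\section{Preliminaries on periods}
\label{periods}

In this section we express the periods of $V_I$ over a subvariety $Z$, and also its degree, as integrals over the affine cone $\widehat Z\subseteq\C^N$. We begin in one variable. The form $\alpha$ below is one of the ground states of the Landau--Ginzburg model with potential $x^d$, which are familiar in physics, see Cecotti and Vafa \cite{CV}. We check the properties that we use.

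Let $K_\lambda$ be the modified Bessel function of the second kind, and put $k_\lambda(s):=s^\lambda K_\lambda(2s)$ for $0<\lambda<1$ and $s>0$. By \cite[\S8.4]{GR}, the function $k_\lambda$ is positive and decreases exponentially at infinity. It has the form $f_1(s^2)+s^{2\lambda}f_2(s^2)$ with $f_1,f_2$ entire, and
\begin{equation}
\label{rec}
k_\lambda'(s)=-2s^{2\lambda-1}k_{1-\lambda}(s).
\end{equation}

\begin{dfn}
For $x=|x|e^{\ii\varphi}\in\C$ put $s:=|x|^d$. Let $\nu:=\frac1d$ and $\sigma:=\ii\,\dd x\wedge\dd\bar x/|x|^2$. Define
$$
A:=c_0\,sK_{1-\nu}(2s),\qquad B:=c_0\,sK_\nu(2s),
$$
where $c_0>0$ is chosen so that $\int_\C(A^2+B^2)\sigma=1$. Then define
\begin{equation}
\label{alpha}
\alpha:=c_0\,k_{1-\nu}(s)\,\dd x+c_0\,\bar x^{d-2}k_\nu(s)\,\dd\bar x=e^{\ii\varphi}A\,\frac{\dd x}{x}+e^{\ii(1-d)\varphi}B\,\frac{\dd\bar x}{\bar x}.
\end{equation}
\end{dfn}

\begin{lemma}
\label{onevar}
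The form $\alpha$ is smooth on $\C$, and it decreases rapidly together with all its derivatives. Moreover:
\begin{itemize}
\item[(i)] $\dd\alpha=\dd(x^d+\bar x^d)\wedge\alpha$, and $\alpha(tx)=t\,\alpha(x)$ for $t\in\mu_d$.
\item[(ii)] $\alpha(x)\wedge\bar\alpha(\zeta x)=-\ii\,\zeta^{-1}(A^2+B^2)\,\sigma$.
\item[(iii)] The function $\kappa:=2AB+\frac1{\sqrt2}(A-B)^2$ satisfies $\int_\C\kappa\sigma<\frac{39}{40}$.
\end{itemize}
Here $\alpha(tx)$ denotes the pull-back of $\alpha$ under $x\mapsto tx$.
\end{lemma}

\begin{proof}
The functions $s^2$, $s^{2\nu}$ and $s^{2-2\nu}$ are integral powers of $x\bar x$, so $\alpha$ is smooth. The decay of the derivatives follows from \eqref{rec}. Writing $\alpha=P\,\dd x+Q\,\dd\bar x$, formula \eqref{rec} gives
$$
\frac{\partial P}{\partial\bar x}=-d\,x^{d-1}Q,\qquad \frac{\partial Q}{\partial x}=-d\,\bar x^{d-1}P,
$$
and the first part of (i) follows. The second part is visible in \eqref{alpha}. Since $\zeta^d=-1$,
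$$
\bar\alpha(\zeta x)=\zeta^{-1}\left(e^{-\ii\varphi}A\,\frac{\dd\bar x}{\bar x}-e^{\ii(d-1)\varphi}B\,\frac{\dd x}{x}\right),
$$
which gives (ii). For (iii) we use \cite[6.576.4]{GR}, which for $0<\lambda,\lambda'<1$ reads
$$
\int_0^\infty tK_\lambda(t)K_{\lambda'}(t)\,\dd t=\frac12\prod_{\pm,\pm}\Gamma\left(1+\frac{\pm\lambda\pm\lambda'}{2}\right).
$$
Put $y:=\pi(\frac12-\nu)\in[\frac\pi6,\frac\pi2)$. By the reflection formula, the integrals of $A^2\sigma$, $B^2\sigma$ and $AB\sigma$ are the same positive multiple of
$$
\frac{\pi(1-\nu)}{\cos y},\qquad\frac{\pi\nu}{\cos y},\qquad\frac{\pi y}{2\sin y}.
$$
Hence $\int_\C2AB\sigma=y\cot y\le\frac{\pi\sqrt3}{6}<0.91$, and so
$$
\int_\C\kappa\sigma=1-\Big(1-\frac1{\sqrt2}\Big)(1-y\cot y)<1-0.29\cdot0.09<\frac{39}{40}.
$$
\end{proof}

For $I\in\mathcal I$ we define an $N$-form on $\C^N$ by
$$
\eta_I:=\alpha_0\wedge\cdots\wedge\alpha_{n+1},\qquad\text{where }\alpha_j:=\begin{cases}\alpha(x_j)&\text{if }j\in I,\\ \bar\alpha(x_j)&\text{if }j\notin I.\end{cases}
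$$

\begin{prop}[Periods as integrals over the cone]
\label{eI}
There are classes $e_I\in V_I$ such that
$$
\int_Ze_I=\int_{\widehat Z}\eta_I
$$
for every $k$-dimensional subvariety $Z\subseteq X$. They are complex combinations of linear cycles, and they satisfy $\bar e_I=e_{I^c}$ and $e_I\cdot\bar e_I=(-1)^kd$.
\end{prop}

\begin{proof}
By Lemma \ref{onevar} (i) we have $\dd\eta_I=\dd(F+\bar F)\wedge\eta_I$. The total space of $\cO_X(-1)$ maps to $\{F=0\}\subseteq\C^N$, so the pull-back of $\eta_I$ to it is closed. This pull-back decreases rapidly along the fibres, with all its derivatives. Integration along the fibres therefore gives a smooth closed $n$-form on $X$. Let $e_I$ be its class. The formula for its periods is Fubini's theorem. Since $g^*\eta_I=\chi_I(g)\eta_I$ and $\bar\eta_I=\eta_{I^c}$, we get $e_I\in V_I$ and $\bar e_I=e_{I^c}$.

A permutation of the coordinates takes $\eta_I$ to $\pm\eta_{I_0}$, so for the remaining claims we may assume $I=I_0$. By Lemma \ref{onevar} (ii),
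$$
\left|\int_\Lambda e_{I_0}\right|=\left|\int_\C\alpha(x)\wedge\bar\alpha(\zeta x)\right|^r=1,
$$
and Proposition \ref{length} applies.
\end{proof}

The next formula is classical for $m(x)=|x|^2$. What matters for us is the freedom in the choice of $m$.

\begin{prop}[The degree as an integral over the cone]
\label{degree}
Let $m:\C\to[0,\infty)$ be a rotation invariant function such that $m(x)/|x|^2$ extends smoothly to $\C$. Assume that $m$ has positive radial derivative on $\C^*$ and tends to infinity with $|x|$. Put
$$
M:=\sum_jm(x_j),\qquad\omega:=\frac1{2\pi}\sum_j\dd m(x_j)\wedge\dd\varphi_j,
$$
where $\varphi_j=\arg x_j$. Then every $k$-dimensional subvariety $Z\subseteq\P^{n+1}$ satisfies
$$
\deg(Z)=\int_{\widehat Z}e^{-M}\,\frac{\omega^r}{r!}.
$$
\end{prop}

\begin{proof}
The form $\vartheta:=\frac1{2\pi M}\sum_jm(x_j)\,\dd\varphi_j$ is smooth on $\C^N\setminus\{0\}$, and $\omega=\dd(M\vartheta)$. It is invariant under the diagonal circle action, and it is constant on the generator $\xi=\sum_j\partial/\partial\varphi_j$. So the contraction of $\dd\vartheta$ with $\xi$ vanishes. Since $\xi$ is tangent to $\widehat Z$, which has real dimension $2r$, the form $(\dd\vartheta)^r$ vanishes on $\widehat Z$. Therefore on $\widehat Z$
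$$
\frac{\omega^r}{r!}=\frac{M^k}{k!}\,\dd M\wedge\vartheta\wedge(\dd\vartheta)^k.
$$
For $t>0$, radial projection identifies $\{M=t\}$ with the Hopf bundle over $\P^{n+1}$. On this bundle $\vartheta$ is a connection form with integral $1$ on the fibres, so $\dd\vartheta$ descends to a representative of $h$. Hence $\vartheta\wedge(\dd\vartheta)^k$ has integral $\deg(Z)$ over $\widehat Z\cap\{M=t\}$. We conclude with $\int_0^\infty e^{-t}t^k\,\dd t=k!$.
\end{proof}

\section{Proof of Theorem \ref{bound}}
\label{pfbound}

We first prove the two pointwise estimates that we need. Let $U$ be a complex $N\times r$ matrix with orthonormal columns, and let $u_0,\ldots,u_{n+1}$ be its rows. Given vectors $v_j=(v_j',v_j'')\in\C^2$, let $D(v_0,\ldots,v_{n+1})$ be the determinant of the $N\times N$ matrix whose $j$-th row is $(v_j'u_j,\,v_j''\bar u_j)$. It is linear in each $v_j$.

\begin{lemma}
\label{det}
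Let $a_j,b_j\ge0$, and put $v_j^+:=(a_j,b_j)$ and $v_j^-:=(b_j,a_j)$. Then, summing over all $2^N$ choices of signs,
$$
\sum|D(v_0^\pm,\ldots,v_{n+1}^\pm)|^2\le\prod_{j=0}^{n+1}\left(2a_jb_j+\frac{(a_j-b_j)^2}{\sqrt2}\right).
$$
\end{lemma}

\begin{proof}
Every linear form $\ell$ on $\C^2$ satisfies, for real $a$ and $b$,
$$
|\ell(a,b)|^2+|\ell(b,a)|^2=2ab\,|\ell(1,1)|^2+(a-b)^2\big(|\ell(1,0)|^2+|\ell(0,1)|^2\big).
$$
For $K\subseteq J\subseteq\{0,\ldots,n+1\}$, let $D_{J,K}$ be the value of $D$ when $v_j$ equals $(1,0)$ on $K$, equals $(0,1)$ on $J\setminus K$, and equals $(1,1)$ outside $J$. Applying the identity in each variable, the sum in the statement becomes
$$
\sum_J\ \prod_{j\notin J}2a_jb_j\ \prod_{j\in J}(a_j-b_j)^2\ \sum_{K\subseteq J}|D_{J,K}|^2.
$$
So it suffices to prove that $\sum_K|D_{J,K}|^2\le2^{-|J|/2}$.

Since $\sum_j\|u_j\|^2=r=N/2$, we have $\prod_j\|u_j\|\le2^{-N/2}$. Hadamard's inequality then gives
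\begin{equation}
\label{sup}
|D_{J,K}|\le2^{(N-|J|)/2}\prod_j\|u_j\|\le2^{-|J|/2}.
\end{equation}
For $I\in\mathcal I$ let $p_I$ be the minor of $U$ with rows $I$. By Cauchy--Binet, $\sum_I|p_I|^2=1$. Laplace expansion along the first $r$ columns gives $D_{J,K}=\sum_{I\cap J=K}\pm p_I\bar p_{I^c}$. Hence
\begin{equation}
\label{sum}
\sum_{K\subseteq J}|D_{J,K}|\le\sum_{I\in\mathcal I}|p_I||p_{I^c}|\le1.
\end{equation}
The claim follows from \eqref{sup} and \eqref{sum}.
\end{proof}

For a complex $N\times N$ matrix $\beta$ with rows $\beta_j$, put $\|\beta\|:=\max_j\|\beta_j\|$. Let $w_I(\beta)$ be the determinant of the matrix with rows $\beta_j$ for $j\in I$ and $\bar\beta_j$ for $j\notin I$. The next lemma is an instance of the Kahane--Salem--Zygmund argument \cite[Chapter 6]{Kahane}.

\begin{lemma}
\label{signs}
Let $L\ge1$, and let $\mathcal S$ be the set of matrices $\beta$ with $\|\beta\|\le2$ and $\sum_{I\in\mathcal I}|w_I(\beta)|^2\le L^2$. There are signs $c_I=\pm1$, with $c_{I^c}=c_I$, such that
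$$
\Big|\sum_{I\in\mathcal I}c_Iw_I(\beta)\Big|\le5N^{\frac32}L\qquad\text{for all }\beta\in\mathcal S.
$$
\end{lemma}

\begin{proof}
Choose the signs uniformly and independently, one for each pair $\{I,I^c\}$. Since $w_{I^c}=\bar w_I$, the sum equals the sum over the pairs of $c_I\cdot2\,\mathrm{Re}\,w_I(\beta)$. For $\beta\in\mathcal S$ the squares of these coefficients add up to at most $2L^2$. By Hoeffding's inequality, for a fixed $\beta\in\mathcal S$ the sum exceeds $4N^{3/2}L$ in absolute value with probability at most $2e^{-4N^3}$.

Let $\mathcal S'\subseteq\mathcal S$ be a maximal subset whose points are at mutual distance at least $5^{-N}$. Comparing volumes in real dimension $2N^2$, and using $N\ge6$, we get
$$
\#\mathcal S'\le(1+4\cdot5^N)^{2N^2}\le5^{2N^2(N+1)}<\tfrac12e^{4N^3}.
$$
So there are signs for which the sum has absolute value at most $4N^{3/2}L$ on all of $\mathcal S'$. Any $\beta\in\mathcal S$ is within $5^{-N}$ of some $\beta'\in\mathcal S'$. Changing one row at a time, Hadamard's inequality gives $|w_I(\beta)-w_I(\beta')|\le N2^{N-1}5^{-N}$. As $\#\mathcal I\le2^N$, the two sums differ by at most $\frac N2(\frac45)^N\le1\le N^{3/2}L$.
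\end{proof}

\noindent\textbf{Proof of Theorem \ref{bound}} Put $q:=\frac{39}{40}$. The form $\kappa\sigma$ is continuous on $\C$ and rotation invariant. By Lemma \ref{onevar} (iii) there is a smooth, positive, rotation invariant $2$-form $\tau$ on $\C$ with
$$
\tau\ge\kappa\sigma,\qquad\int_\C\tau=q.
$$
Define $m$ by
$$
q\,e^{-2m(x)}=\int_{|y|\ge|x|}\tau.
$$
If $\tau_0$ is the density of $\tau$, then $\int_{|y|\le|x|}\tau=|x|^2\int_{|y|\le1}\tau_0(xy)$, where the last integral is taken with respect to Lebesgue measure. So $m$ satisfies the hypotheses of Proposition \ref{degree}, whose notation we keep. On $\C^*$ write $\frac1{2\pi}\dd m\wedge\dd\varphi=f\sigma$ with $f>0$. Differentiating the definition of $m$ gives $\tau=2q\,e^{-2m}f\sigma$. Hence the functions $a:=e^mA/\sqrt f$ and $b:=e^mB/\sqrt f$ satisfy
\begin{equation}
\label{ab}
2ab+\frac{(a-b)^2}{\sqrt2}\le2q,\qquad\text{and so}\qquad a^2+b^2\le2\sqrt2\,q<4.
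\end{equation}
Let $c_I$ be the signs given by Lemma \ref{signs} for $L:=(2q)^{N/2}$, and put
$$
\eta:=\sum_{I\in\mathcal I}c_I\eta_I,\qquad\gamma_0:=\sum_{I\in\mathcal I}c_Ie_I.
$$
By Proposition \ref{eI}, the class $\gamma_0$ is real and primitive, it is a combination of linear cycles, and
\begin{equation}
\label{square}
\gamma_0\cdot\gamma_0=(-1)^kd\binom Nr.
\end{equation}

Let $Z\subseteq X$ be a subvariety of dimension $k$. If $Z$ lies in a coordinate hyperplane, then $\eta$ restricts to zero on $\widehat Z$. Otherwise, almost every point of $\widehat Z$ is smooth and has non-zero coordinates. Fix such a point, and let $T$ be the tangent space of $\widehat Z$ there. The covectors
$$
y_j:=\sqrt{f(x_j)}\;e^{\ii d\varphi_j/2}\,\frac{\dd x_j}{x_j}
$$
satisfy $\omega=\ii\sum_jy_j\wedge\bar y_j$. Writing $a_j=a(x_j)$ and $b_j=b(x_j)$, formula \eqref{alpha} gives
$$
e^{m(x_j)}\alpha(x_j)=\theta_j\,(a_jy_j+b_j\bar y_j),\qquad e^{m(x_j)}\bar\alpha(x_j)=\bar\theta_j\,(b_jy_j+a_j\bar y_j),
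$$
where $\theta_j=e^{\ii(1-d/2)\varphi_j}$ has modulus one. Choose complex linear forms $t_1,\ldots,t_r$ on $T$ with $\omega|_T=\ii\sum_lt_l\wedge\bar t_l$. Then $y_j|_T=\sum_lu_{jl}t_l$, where the matrix $U=(u_{jl})$ has orthonormal columns.

The forms $\sqrt2\,\mathrm{Re}\,t_1,\sqrt2\,\mathrm{Im}\,t_1,\ldots,\sqrt2\,\mathrm{Re}\,t_r,\sqrt2\,\mathrm{Im}\,t_r$ are a real basis of covectors on $T$. Their wedge product is $\omega^r/r!$, and they differ from the $t_l,\bar t_l$ by a unitary matrix. Let $\beta_j\in\C^N$ be the vector of coefficients of $e^{m(x_j)}\alpha(x_j)|_T$ in this basis. Then
$$
\eta_I|_T=w_I(\beta)\,e^{-M}\frac{\omega^r}{r!}\Big|_T.
$$
Moreover $\|\beta_j\|^2=(a_j^2+b_j^2)\|u_j\|^2\le4$, and $|w_I(\beta)|=|D(v_0^\pm,\ldots,v_{n+1}^\pm)|$, with the sign $+$ exactly for $j\in I$. By Lemma \ref{det} and \eqref{ab} we have $\sum_I|w_I(\beta)|^2\le(2q)^N$. So $\beta\in\mathcal S$, and therefore
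$$
\big|\eta|_T\big|\le5N^{\frac32}(2q)^{\frac N2}\,e^{-M}\frac{\omega^r}{r!}\Big|_T.
$$
Integrating over $\widehat Z$, and using Propositions \ref{eI} and \ref{degree}, we obtain
$$
\left|\int_Z\gamma_0\right|\le5N^{\frac32}(2q)^{\frac N2}\deg(Z).
$$
Now take $\gamma:=\binom Nr^{-1/2}\gamma_0$. Its square is $(-1)^kd$ by \eqref{square}. Inequality \eqref{mainbound} follows from $\binom Nr\ge2^N/\sqrt{2N}$ and $5\cdot2^{1/4}<6$.
\qed

\section{Proof of Theorem \ref{nef}}
\label{pfnef}

For $n=1200$ we have
$$
\log\varepsilon_n=\log6+\tfrac74\log1202-601\log\tfrac{40}{39}<1.8+12.5-15.2<0,
$$
and $\varepsilon_n$ decreases from there on. So we may choose $\varepsilon$ with $\varepsilon_n<\varepsilon<1$. By Theorem \ref{bound} the classes $\varepsilon_nh^k\pm\gamma$ are nef. By Remark \ref{interior}, the classes
$$
\delta_1:=\varepsilon h^k+\gamma,\qquad\delta_2:=\varepsilon h^k-(-1)^k\gamma
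$$
are interior to $\Nef(X)$. As $\gamma$ is primitive,
$$
\delta_1\cdot\delta_2=d\,(\varepsilon^2-1)<0.
$$
These conditions are open, so they still hold after moving $\delta_1$ and $\delta_2$ to nearby rational classes of $\Num(X)$. Each of the two is negative on a nef class, so neither is pseudoeffective.
\qed

\section{The cone map and its Hodge locus}
\label{hodge}

In this section and the next we use the notation of Theorem \ref{cone}, and we put $F:=G+ug$. The hyperplane section $C:=X\cap\{u=0\}$ is the cone over $Y$ with vertex $p=\{x=u=0\}$. Since $X$ is smooth at $p$, we have $g(p)\neq0$. Hence $X\cap\{x=0\}$ is finite, and its complement $X^\circ$ in $X$ satisfies $H^n(X^\circ)=H^n(X)$.

\begin{dfn}
The divisor $C\setminus\{p\}$ of $X^\circ$ is smooth, and it is a line bundle over $Y$. The \textit{cone map}
$$
\cn:H^{n-2}(Y)\to H^n(X)
$$
is the pull-back to $C\setminus\{p\}$ followed by the Gysin map.
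\end{dfn}

This map takes the class of a subvariety to the class of the cone over it. It is defined over $\mathbb Q$ and has Hodge type $(1,1)$. Its values are Poincar\'e dual to fixed homology classes of $C$, so they are flat when $g$ varies. When $g$ does not involve $x$, a cone is the join with a point, and its periods were computed by Duque Franco and Villaflor Loyola \cite{DV}. We only need the following.

\begin{prop}
\label{inj}
We have $\cn(h^{k-1})=h^k$. If $\beta,\beta'\in H^{n-2}(Y)$ are primitive, then so are their images, and $\cn(\beta)\cdot\cn(\beta')=(1-d)\,\beta\cdot\beta'$. In particular $\cn$ is injective.
\end{prop}

\begin{proof}
The cone over a linear section of $Y$ is a linear section of $X$, which gives the first claim. Let $\widetilde X$ be the blow-up of $X$ at $p$, with exceptional divisor $E=\P^{n-1}$. The strict transform $\widetilde C$ of $C$ is a $\P^1$-bundle over $Y$, and it meets $E$ transversally along $Y$. Since $u=-G/g$ near $p$, its class is $h-dE$. Let $\widetilde\beta\in H^n(\widetilde X)$ be the Gysin image of the pull-back of $\beta$ to $\widetilde C$. Its restriction to $E$ is the Gysin image of $\beta$, which is zero because $\beta$ is primitive. Hence $\widetilde\beta$ is the pull-back of $\cn(\beta)$.

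On $\widetilde C$ the class $h-E$ is the pull-back of the hyperplane class of $Y$, and $hE=0$. So $h^k=h(h-E)^{k-1}$ there. Both $h$ and $E$ have degree one on the fibres of $\widetilde C\to Y$. It follows that $\cn(\beta)\cdot h^k=\beta\cdot h^{k-1}=0$, and that
$$
\cn(\beta)\cdot\cn(\beta')=\int_{\widetilde C}\beta\,\beta'\,(h-dE)=(1-d)\,\beta\cdot\beta'.
$$
\end{proof}

Let $\mathcal U\subseteq\C[x,u,z]_{d-1}$ be the open set of forms $g$ for which $X=X_g$ is smooth. It contains $g_0:=u^{d-1}+z^{d-1}$. We now find the classes whose Hodge locus contains all of $\mathcal U$. We use the infinitesimal method of \cite{CGGH}, carried to second order.

\begin{prop}
\label{NL}
For very general $g\in\mathcal U$, every rational Hodge class in $H^n(X_g)$ belongs to the image of $\cn$.
\end{prop}

\begin{proof}
Let $\mathcal H$ be the space of flat sections of $H^n(X_g,\C)_\prim$, over the universal cover of $\mathcal U$, that are everywhere of type $(k,k)$. Outside a countable union of proper Hodge loci, which are algebraic by \cite{CDK}, every primitive rational Hodge class extends to an element of $\mathcal H$. The space $\mathcal H$ contains $\cn(H^{k-1,k-1}(Y)_\prim)$. By Proposition \ref{inj} it is therefore enough to show that
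\begin{equation}
\label{dimH}
\dim\mathcal H\le\dim H^{k-1,k-1}(Y)_\prim.
\end{equation}

Fix $\delta\in\mathcal H$, and let $\Omega$ be the standard generator of $H^0(\P^{n+1},\Omega^{n+1}(n+2))$. For a form $P(x,u,z)$ of degree $ld-n-2$, which we call of \textit{level} $l$, put
$$
\langle P\rangle:=(l-1)!\ \delta\cdot\res\left(\frac{P\Omega}{F^l}\right).
$$
We use two results of Griffiths \cite{Griffiths}. First, the residues of level $l$ span the step $n+1-l$ of the Hodge filtration of $H^n(X)_\prim$. Second, for each variable $y$ one can reduce the order of the pole:
\begin{equation}
\label{pole}
\Big\langle P\,\frac{\partial F}{\partial y}\Big\rangle=\Big\langle\frac{\partial P}{\partial y}\Big\rangle.
\end{equation}
Since $\delta$ has type $(k,k)$, it is determined by the numbers $\langle P\rangle$ of level $k+1$ at a single point. For the same reason $\langle P\rangle=0$ identically in $g$ when $P$ has level $k$. Forms of level $k$ exist, because $kd-n-2=k(d-2)-2\ge0$. Differentiating $\langle P\rangle$ with respect to $g$ in the direction $g'$ gives $-\langle ug'P\rangle$. Doing this once and twice, in all directions, we get
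\begin{equation}
\label{vanish}
\langle uP\rangle=0\ \text{ if $uP$ has level }k+1,\qquad\langle u^2P\rangle=0\ \text{ if $u^2P$ has level }k+2.
\end{equation}

We evaluate at a point over $g_0$, where $F=G(x)+u^d+uz^{d-1}$. Let $Q=Q(x)$ be a form such that $z^bQ$ has level $k+1$. Apply \eqref{pole} to $z^{b+1}Q$ with $y=z$, and to $uz^bQ$ with $y=u$. This gives
$$
(d-1)\langle uz^{b+d-1}Q\rangle=(b+1)\langle z^bQ\rangle,\qquad d\,\langle u^dz^bQ\rangle+\langle uz^{b+d-1}Q\rangle=\langle z^bQ\rangle.
$$
By \eqref{vanish} we have $\langle u^dz^bQ\rangle=0$. Hence $\langle z^bQ\rangle=0$ unless $b=d-2$. Together with the first half of \eqref{vanish}, this shows that $\delta$ is determined by the linear form
$$
Q\mapsto\langle z^{d-2}Q\rangle,\qquad Q\in\C[x]_{k(d-2)}.
$$
By \eqref{pole} and the vanishing in level $k$, this linear form kills the Jacobian ideal $J^G$. Since $(\C[x]/J^G)_{k(d-2)}\simeq H^{k-1,k-1}(Y)_\prim$ by \cite{Griffiths}, inequality \eqref{dimH} follows.
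\end{proof}

\section{Proof of Theorem \ref{cone}}
\label{pfcone}

The decomposition $F=G+ug$ presents $X^\circ$ as a finite cover of a variety with a torus action. Let
$$
V:=\{G(x)+uv=0\}
$$
inside the total space of $\cO(1)\oplus\cO(d-1)$ over $\P^{n-1}$, with fibre coordinates $u,v$. This is the equation that appears in Kn\"orrer periodicity \cite{Knorrer}. The variety $V$ is smooth of dimension $n$. Since $z^{d-1}$ occurs in $g$, the map
$$
\pi:X^\circ\to V,\qquad(x,u,z)\mapsto(x,u,g(x,u,z)),
$$
is finite and flat of degree $d-1$. The group $\C^*$ acts on $V$ by $t\cdot(x,u,v)=(x,tu,t^{-1}v)$. The projection $\pr:V\to\P^{n-1}$ is flat with reduced fibres. A fibre is a single orbit outside $Y$, and a union of two lines over $Y$.

The smooth divisor $\{u=0\}\subseteq V$ is the total space of $\cO_Y(d-1)$. Pulling back to it from $Y$ and pushing forward to $V$ defines a map $\cn_V$, both on cycles and on cohomology. The scheme theoretic preimage of this divisor under $\pi$ is $C\setminus\{p\}$, so
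\begin{equation}
\label{pull}
\pi^*\circ\cn_V=\cn.
\end{equation}

\begin{lemma}
\label{degenerate}
Every effective $k$-cycle of $V$ is rationally equivalent to $\cn_V(Z)$ for some effective $(k-1)$-cycle $Z$ of $Y$, possibly zero.
\end{lemma}

\begin{proof}
We first reduce to invariant cycles, as in \cite{Hirschowitz,FMSS}. Given a subvariety $W\subseteq V$, take the closure of $\{(t,t\cdot w):t\in\C^*,w\in W\}$ in $\C\times V$. Its fibre over $0$ is an effective cycle rationally equivalent to $W$. The support of this fibre is invariant, and so are its components since $\C^*$ is connected. We may thus assume that $W$ is an invariant subvariety of dimension $k$. Let $\ell(x)$ be a general linear form.

Suppose that $W$ lies in the fixed locus $\{u=v=0\}=Y$. The function $v/\ell^{d-1}$, on the total space of $\cO_W(d-1)$, shows that $W\sim(d-1)\cn_V(W\cdot\{\ell=0\})$.

Otherwise the general orbit in $W$ is a curve. Then $T:=\overline{\pr(W)}$ has dimension $k-1$, and $W$ is a component of $\pr^{-1}(T)$. Let $\Pi\subseteq\P^{n-1}$ be a general linear space of dimension $k$. The function $u/\ell$ on $\pr^{-1}(\Pi)$ shows that $\pr^*(\Pi\cap\{\ell=0\})\sim\cn_V(\Pi\cdot Y)$. Therefore
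\begin{equation}
\label{prT}
\pr^*T\sim\deg(T)\,\cn_V(\Pi\cdot Y).
\end{equation}
If $T\not\subseteq Y$, then $W=\pr^*T$ and we are done. If $T\subseteq Y$, then $\pr^*T=\cn_V(T)+W'$, where $W'$ is the component on which $v=0$. It remains to treat $W=W'$. Let $\widetilde T\subseteq\P^{n-1}$ be the cone over $T$ with a general vertex. It has dimension $k$ and degree $\deg(T)$, and it is not contained in $Y$. So $\widetilde T\cdot Y=T+T'$ with $T'$ effective, and this cycle is rationally equivalent to $\deg(T)\,\Pi\cdot Y$ on $Y$. By \eqref{prT} we get $W'\sim\cn_V(T')$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{cone}} Consider the endomorphism $\Psi:=\frac1{d-1}\pi^*\pi_*$ of $H^n(X^\circ)=H^n(X)$. Since $\pi_*\pi^*=d-1$, formula \eqref{pull} shows that $\Psi$ is the identity on $\cn(H^{n-2}(Y))$.

Let $W\subseteq X$ be a subvariety of dimension $k$. By Lemma \ref{degenerate} we have $\pi_*(W\cap X^\circ)\sim\cn_V(Z)$ with $Z$ effective. Hence
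$$
\Psi[W]=\tfrac1{d-1}\cn[Z]\in\cn(\Eff(Y)).
$$
As $\cn$ is injective, $\Phi:=\cn^{-1}\circ\Psi$ is a well defined map from $\Num(X)$ to $\Num(Y)$. It satisfies $\Phi\circ\cn=\mathrm{id}$ and $\Phi(\Eff(X))\subseteq\Eff(Y)$. The last inclusion is an equality because $\cn(\Eff(Y))\subseteq\Eff(X)$. This proves (i).

If $g$ is very general, then $\Num(X)\subseteq\cn(H^{n-2}(Y))$ by Proposition \ref{NL}. So $\cn\circ\Phi=\Psi$ is the identity on $\Num(X)$, and (ii) follows from (i).
\qed

\section{Proof of Theorem \ref{round}}
\label{pfround}

In view of Theorem \ref{cone} we only have to find suitable surfaces in $\P^3$.

\begin{prop}
\label{surfaces}
For every $d\ge5$ there is a smooth surface $S\subseteq\P^3$ of degree $d$ whose Mori cone $\Psef(S)$ is not polyhedral.
\end{prop}

\begin{proof}
Let $G_1,G_2$ be forms of bidegrees $(1,d-1)$ and $(d-1,1)$ in $(x_0,x_1;x_2,x_3)$. Assume that they define smooth curves $\Gamma_1,\Gamma_2\subseteq\P^1\times\P^1$ which meet transversally. Let $S'$ be the blow-up of $\P^1\times\P^1$ at the $(d-1)^2+1$ points of $\Gamma_1\cap\Gamma_2$, and put
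$$
S:=\{G_1+G_2=0\}\subseteq\P^3.
$$
Write $G_1=x_0P+x_1Q$. Since $\Gamma_1$ is smooth, the binary forms $P$ and $Q$ have no common zero. So $S$ is smooth along the line $\{x_0=x_1=0\}$, and by symmetry also along $\{x_2=x_3=0\}$. Blowing up these two lines in $\P^3$ therefore does not change $S$. The blow-up is a $\P^1$-bundle over $\P^1\times\P^1$, with fibre coordinates $(t:t')$ given by the substitution $(tx_0,tx_1,t'x_2,t'x_3)$. In it $S$ has equation
$$
t'^{\,d-2}G_1+t^{d-2}G_2=0.
$$
Raising the fibre coordinates to the power $d-2$ gives a surjective morphism $S\to S'$, which is \'etale outside the two lines. In particular $S$ is smooth.

We claim that $\Gamma_1\cap\Gamma_2$ can be made to contain eight very general points. The tuples $(\Gamma_1,\Gamma_2,p_1,\ldots,p_8)$, with $\Gamma_1,\Gamma_2$ as above and $p_i\in\Gamma_1\cap\Gamma_2$ distinct, form a variety of dimension $2(2d-1)$. The system $|\Gamma_j|$ cuts out on $\Gamma_j\simeq\P^1$ the complete system of degree $2d-2\ge8$. So the eight points impose independent conditions on it. Hence the non-empty fibres of the projection to $(\P^1\times\P^1)^8$ have dimension $2(2d-9)$. The image then has dimension $16$, which proves the claim.

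For such a choice, $S$ maps onto the blow-up of $\P^1\times\P^1$ at eight very general points. This is the blow-up of $\P^2$ at nine very general points. It has infinitely many $(-1)$-curves by Nagata \cite[Theorem 4a]{Nagata}, and each of them spans an extremal ray of its Mori cone. Push-forward under a surjective morphism of projective surfaces maps the effective cone onto the effective cone. We conclude by Remark \ref{image}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{round}} For $d\ge5$, part (i) follows by applying Theorem \ref{cone} (ii) repeatedly, starting from the surface of Proposition \ref{surfaces}.

Let $d=4$. The Fermat quartic surface has Picard number $20$ and an infinite automorphism group \cite{Segre}. Its Mori cone is the closure of the cone spanned by its $(-2)$-curves \cite{Kovacs}. There are infinitely many such curves, since otherwise a subgroup of finite index of the automorphism group would fix an ample class. So this cone is not polyhedral. A binary form $y_1^4+y_2^4$ has a linear factor $u$. Hence the Fermat quartic of dimension $n$ is of the form considered in Theorem \ref{cone}, with $Y$ the Fermat quartic of dimension $n-2$. Part (i) now follows by induction from Theorem \ref{cone} (i) and Remark \ref{image}.

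For (ii) we use K3 surfaces without $(-2)$-curves, as in \cite{Cutkosky} and in Tschinkel's example. Every even lattice of signature $(1,\rho-1)$ with $\rho\le10$ is the Picard lattice of a projective K3 surface \cite[Corollary 2.9]{Morrison}. Take a surface $S$ with lattice $\langle4\rangle\oplus\langle-8\rangle^{\oplus(\rho-1)}$. All intersection numbers on $S$ are divisible by $4$, so there are no $(-2)$-curves. Hence the generator $H$ of the first summand is ample, after a change of sign if necessary, and $\Psef(S)$ is the closed positive cone
$$
\{(a,b):a\ge0,\ 4a^2\ge8\|b\|^2\}.
$$
The class $H$ is primitive, and no curve has degree $1$ or $2$ with respect to it. By Saint-Donat \cite{SD}, it embeds $S$ as a quartic in $\P^3$. Repeated use of Theorem \ref{cone} (ii) finishes the proof.
\qed

\section{Final remarks}

Two questions remain open. The first is whether $\Psef(X)$ is polyhedral for every smooth cubic hypersurface. Theorem \ref{cone} applied to a cubic surface only gives cubics whose effective cone is generated by $27$ linear cycles. It also shows that a single non-polyhedral cubic fourfold would give examples in all higher even dimensions.

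The second is the least dimension in which a smooth hypersurface has a nef class that is not pseudoeffective. We have not tried to optimize the bound $1200$. The constant in Lemma \ref{onevar} (iii) is dictated by $d=3$, and the integral of $\kappa\sigma$ decreases to $\frac1{\sqrt2}$ as $d$ grows. However, Lemma \ref{signs} loses a polynomial factor, so the method says nothing in small dimension. In particular we do not know whether there is an example among fourfolds in $\P^5$.

\end{document}
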